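\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P_2(\mathbb R^d)}
\newcommand{\W}{\mathrm W_2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\G}{\mathsf G}
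\newcommand{\gw}{\nabla_{\!\mathrm W}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Wasserstein diffusions in every dimension]{Wasserstein diffusions in every dimension\\ from constrained Brenier potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct diffusion processes on the Wasserstein space $\PP$, for every $d$, with two properties of Brownian motion that, to our knowledge, had been obtained only for $d=1$. The randomness acts on the Brenier potential from a fixed source measure, which is constrained to the cone of convex functions.

The first process has Otto's metric as its carr\'e du champ and a fully supported invariant measure. Its intrinsic distance is $\W$, and Varadhan's formula holds for all sets of positive measure. If the invariant measure is weighted by an energy that is $\lambda$-convex along generalized geodesics, a logarithmic Sobolev inequality holds with constant at least $\lambda$.

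The second process solves a reflected stochastic equation from every initial measure. Its semigroup maps bounded measurable functions to $\W$-Lipschitz functions, with constant $(2t)^{-1/2}$ in all dimensions. This noise makes nonlinear continuity equations well posed in law for every bounded measurable velocity field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Motivation and introduction}

\subsubsection*{Motivation}
Otto's calculus \cite{Ott01} treats $(\PP,\W)$ as a Riemannian manifold. It comes with no Riemannian volume, and so with no Brownian motion. A substitute is wanted in order to perturb gradient flows and to restore uniqueness in mean-field models. Two properties of Brownian motion on a manifold serve as benchmarks.

\begin{enumerate}[(Q1),leftmargin=*]
\item \emph{Geometry.} Is there a diffusion $(\mu_t)$ on $\PP$, reversible for a fully supported probability measure $\m$, whose Dirichlet form is $\int\|\gw u(\mu)\|^2_{L^2(\mu)}\dd\m(\mu)$, and which satisfies Varadhan's formula
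\begin{equation}\label{eq:varadhan}
\lim_{t\to0}4t\log\mathbb P_\m(\mu_0\in U_0,\ \mu_t\in U_1)=-\essinf_{(\mu,\nu)\in U_0\times U_1}\W(\mu,\nu)^2
\end{equation}
for all Borel sets $U_0,U_1$ of positive measure?
\item \emph{Smoothing.} Is there a diffusion on $\PP$, defined from every starting point, whose semigroup maps bounded measurable functions to $\W$-Lipschitz functions, with a constant that is integrable at $t=0$?
\end{enumerate}

\noindent
Asking for \eqref{eq:varadhan} for \emph{all} sets of positive measure forces ergodicity, and so excludes mixtures of finite particle systems. In dimension one, (Q1) was answered by von Renesse and Sturm \cite{vRS09}, over the interval and the circle, and (Q2) by Delarue and Hammersley \cite{DH25}. Both constructions use quantile functions, which identify the Wasserstein space isometrically with a convex subset of a Hilbert space. No such isometry exists for $d\ge2$, and as far as we know both questions have remained open there.

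\subsubsection*{A constrained noise}
Following a suggestion of Modin \cite{Mod17}, Dumont, Lacombe and Vialard \cite{DLV26} compute optimal transport maps as follows. They fix a source $\rho$ and represent each measure as $(\nabla\phi)_*\rho$ with $\phi$ convex. They then run a Hilbertian gradient flow \emph{constrained} to the cone of such maps, on which every functional that is convex along generalized geodesics becomes convex in the ordinary sense.

We use this idea to produce noise. Let $K$ be the cone of convex potentials. We condition a Gaussian measure $\cN(0,A^{-1})$ to $K$, which gives a log-concave measure on $K$ and a measure on $\PP$. We also study the associated constrained equation
\begin{equation}\label{eq:intro-spde}
\mathrm d\phi_t=-A\phi_t\dd t+\sqrt2\dd B_t+\mathrm d\eta_t,\qquad \mu_t=(\nabla\phi_t)_*\rho,
\end{equation}
where $B$ is a cylindrical Brownian motion on $L^2(\rho)$ and the reflection $\eta$ keeps $\phi_t$ convex.

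The chart $\mu\mapsto\phi$ is not an isometry, and two facts make up for this. First, Otto's norm of a variation $h$ of the potential lies between the flat norms $\|h\|_{L^2(\rho)}$ and $\|\nabla h\|_{L^2(\rho)}$. Second, smooth uniformly convex potentials can be joined by almost minimizing curves of such potentials, although Wasserstein geodesics need not stay in that class.

\subsection{Contributions and outline}
We answer both questions affirmatively for every $d$.

\begin{theorem*}[Theorems \ref{thm:exist}, \ref{thm:varadhan} and \ref{thm:lsi} -- A Wasserstein diffusion with Varadhan's formula]
Let $d\ge1$. There is a fully supported probability measure $\m_0$ on $\PP$, carried by absolutely continuous measures, for which Otto's Dirichlet form is closable on cylinder functions and generates a diffusion satisfying \eqref{eq:varadhan} and a logarithmic Sobolev inequality. The same holds for the measure proportional to $e^{-\beta\,\mathrm{KL}(\cdot|\gamma)}\m_0$, where $\beta>0$ and $\gamma=e^{-V}\mathrm dx$ with $V$ finite and $\lambda$-convex, $\lambda\ge0$. The logarithmic Sobolev constant is then at least $\beta\lambda$.
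\end{theorem*}

\begin{theorem*}[Theorems \ref{thm:smooth} and \ref{thm:reg} -- Smoothing and regularization by noise]
Let $d\ge1$. Equation \eqref{eq:intro-spde} defines a Markov process on $\PP$, started from any point and reversible for $\m_0$. For every bounded Borel function $f$,
\begin{equation}\label{eq:intro-smooth}
|P_tf(\mu)-P_tf(\nu)|\le\frac{\|f\|_\infty}{\sqrt{e^{2t}-1}}\,\W(\mu,\nu).
\end{equation}
Let $b(t,x,\mu)$ be any Borel velocity field with $\|b(t,\cdot,\mu)\|_{L^2(\mu)}\le L$. When this noise is added to the equation $\partial_t\mu_t+\dv(b(t,\cdot,\mu_t)\mu_t)=0$, a weak solution exists and is unique in law, and \eqref{eq:intro-smooth} holds for it with $4\max(t^{-1/2},40L)$ in place of $(e^{2t}-1)^{-1/2}$.
\end{theorem*}

These results have three limitations. The two questions are answered by two different processes with a common invariant measure, and we do not know whether one process can answer both when $d\ge2$. The measure $\m_0$ depends on choices; it is not Sturm's entropic measure, about which we prove nothing. Finally, the second process is $\W$-continuous for $t>0$, but we only prove that it attains its initial value in the narrow topology.

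\subsubsection*{Outline}
Section \ref{sec:chart} describes the Wasserstein geometry in terms of potentials and defines the reference measures. Section \ref{sec:otto} treats (Q1). Section \ref{sec:spde} treats (Q2) and regularization by noise. Two standard arguments are given in Appendix \ref{app}.

\subsection{Related works}

\subsubsection*{Wasserstein diffusions}
In dimension one, D\"oring and Stannat \cite{DS09} proved a logarithmic Sobolev inequality for the process of \cite{vRS09}, and Konarovskyi and von Renesse \cite{KvR19} obtained a Varadhan formula for a coalescing particle system. Several processes are known in higher dimension. Sturm \cite{Stu24} uses the entropic measure on a closed manifold, defines the Dirichlet form by relaxation, and shows that it is nondegenerate on spheres and tori. Dello Schiavo \cite{Del22} proves closability for the Dirichlet--Ferguson measure. His process preserves the masses of the atoms, so it is not ergodic and satisfies only the upper bound in \eqref{eq:varadhan}.

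The closest construction to ours is that of Ren and Wang \cite{RW24}. They push forward a Gaussian measure on the space of \emph{all} maps, and obtain closability and a logarithmic Sobolev inequality. Energy weights are added in \cite{RRWW25}. We know of no proof of the lower bound in \eqref{eq:varadhan} in that setting. Working with optimal maps only makes the parametrization injective and the entropy convex, and we use both properties.

\subsubsection*{Regularization by noise}
The rearranged stochastic heat equation \cite{DH25} is a reflected equation for quantile functions. Its smoothing constant has order $t^{-\alpha}$ with $\alpha\in(\frac34,1)$, and it is applied to mean field games in \cite{DO24}. Marx \cite{Mar21} had earlier restored weak uniqueness for some McKean--Vlasov equations by a Girsanov argument. These works are one-dimensional. Delarue \cite{Del19} allows any dimension, but his noise acts on a random variable representing the measure, and the state of the resulting Markov process is that random variable.

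\subsubsection*{Stability of Brenier potentials}
Brenier potentials are Lipschitz functions of the target, from $\W$ to $L^2(\rho)$. This recent result is due to OpenAI \cite{OAI26} and to Letrouit and Manole \cite{LM26}, who found the sharp constant for strongly log-concave sources; see also \cite{Rua26}. It is essential to Section \ref{sec:spde}. Lemma \ref{lem:compare} and Corollary \ref{cor:LM} restate it and are not new. We include the Bochner argument as presented by Han and Zhu \cite{HZ26}.

\subsubsection*{Diffusions in convex sets}
Reversible diffusions for log-concave measures on Hilbert spaces are constructed in \cite{ASZ09}, and their smoothing in the Hilbert norm is well known. We need a pathwise construction. For this we combine penalization, as in \cite{Zam01}, with R\u a\c scanu's method \cite{Ras96} for convex sets that have interior points in a smaller space. We also borrow coupling by change of measure \cite{ATW06}, the forward--backward decomposition of \cite{LZ88}, and the finite-dimensional conditioning used for Rademacher's theorem on Wiener space \cite{ES93}.

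\subsection*{Notation}
\begin{itemize}[leftmargin=7mm]
\item $\Omega$ is the open unit ball of $\R^d$, and $\rho$ is the standard Gaussian measure conditioned on $\Omega$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2(\rho)$ norm and scalar product of functions or vector fields, and $L^2_\rho$ for the space of square-integrable vector fields.
\item $\cH\supset\cH^1\supset\cX\supset\cQ$ consist of the functions of zero $\rho$-mean in $L^2(\rho)$, in $W^{1,2}(\Omega)$, in $C^2(\overline\Omega)$, and among polynomials. The norm of $\cH^1$ is $\|\nabla h\|$, and $\|h\|_\cX=\max_{\overline\Omega}(|h|+|\nabla h|+|\nabla^2h|_{\rm op})$. The space $\cQ$ is dense in the other three. We let $q\in\cQ$ be $|z|^2/2$ minus its mean.
\item $K\subset\cH$ is the closed convex cone of convex functions, and $K_+=\{\phi\in\cX:\nabla^2\phi>0\text{ on }\overline\Omega\}$. The set $K_+$ is convex and open in $\cX$, and it carries the topology of $\cX$. It is dense in $K$ for $\cH$ and in $K\cap\cH^1$ for $\cH^1$: dilate, mollify, recenter, and add a small multiple of $q$.
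\item $\pi(\phi)=(\nabla\phi)_*\rho$.
\end{itemize}

\subsection{Technical background}

\subsubsection{Optimal transport}\label{sec:bg-ot}
By Brenier's theorem \cite{Bre91} and the qualitative stability of optimal maps \cite[Corollary 5.23]{Vil09}, $\pi$ is a homeomorphism from $K\cap\cH^1$, with the $\cH^1$ norm, onto $(\PP,\W)$. We write $\phi_\mu=\pi^{-1}(\mu)$. A functional $D$ is $\lambda$-convex along generalized geodesics with anchor point $\rho$ exactly when $D(\pi(\phi))-\frac\lambda2\|\nabla\phi\|^2$ is convex on $K\cap\cH^1$ \cite{DLV26}.

We use the following theorem of Caffarelli \cite{Caf96} and Urbas \cite{Urb97}, which is elementary for $d=1$. If $\nu$ is carried by a ball $R\Omega$, with a density that is smooth and positive up to the boundary, then $\phi_\nu\in C^\infty(\overline\Omega)$ and $\nabla\phi_\nu$ is a diffeomorphism onto $R\overline\Omega$. In particular $\phi_\nu\in K_+$.

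\subsubsection{Dirichlet forms}\label{sec:bg-df}
A \emph{cylinder function} and its Wasserstein gradient are given by
\[
u(\mu)=g\Big(\int f_1\dd\mu,\dots,\int f_k\dd\mu\Big),\qquad \gw u(\mu)=\sum_{i=1}^k\partial_ig(\cdots)\nabla f_i,
\]
with $g\in C^1_b(\R^k)$ and $f_i\in C^1_b(\R^d)$. We rely on two theorems.

\begin{enumerate}[(a),leftmargin=*]
\item \emph{Density in energy} (Fornasier, Savar\'e and Sodini \cite{FSS23}). Let $\m$ be a finite Borel measure on $\PP$ and let $u$ be bounded and $\W$-Lipschitz. There are cylinder functions $u_j\to u$ in $L^2(\m)$ such that $\|\gw u_j(\mu)\|_{L^2(\mu)}$ converges in $L^2(\m)$ to a function bounded by $\Lip(u)$.
\item \emph{Short-time asymptotics} (Hino and Ram\'irez \cite{HR03}). Let $\cE(u)=\int\Gamma(u)\dd\m$ be a conservative local symmetric Dirichlet form on a probability space, with domain $\cF$, carr\'e du champ $\Gamma$ and semigroup $(T_t)$. For sets $U_0,U_1$ of positive measure, $4t\log\int_{U_0}T_t1_{U_1}\dd\m\to-\mathsf d(U_0,U_1)^2$ as $t\to0$, where
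\[
\mathsf d(U_0,U_1)=\sup\Big\{\essinf_{U_1}u-\esssup_{U_0}u:\ u\in\cF\cap L^\infty,\ \Gamma(u)\le1\Big\}.
\]
\end{enumerate}

\subsubsection{Constrained flows in Hilbert spaces}\label{sec:bg-hilbert}
Let $\Psi$ be proper, convex and lower semicontinuous on $\cH$, let $\phi_0$ be in the closure of its domain, and let $g\in L^2(0,T;\cH)$. Then $\dot\phi+\partial\Psi(\phi)\ni g$ has a unique solution starting at $\phi_0$. It is continuous on $[0,T]$ and locally absolutely continuous on $(0,T]$ \cite[Theorem 3.6]{Bre73}. If functionals $\Psi_n$ of the same kind increase to $\Psi$, their resolvents converge \cite[Chapter 3]{Att84}, and the corresponding solutions converge uniformly on $[0,T]$ \cite[Theorem 3.16]{Bre73}.

\section{The cone of potentials as a chart}\label{sec:chart}

\subsection{Otto's metric on the cone}
For $\phi\in K_+$, let $\cT_\phi$ be the closure in $L^2_\rho$ of $\{\nabla f\circ\nabla\phi:f\in C^1_b(\R^d)\}$. This is the Wasserstein tangent space at $\pi(\phi)$, pulled back to $\Omega$. Let $\Pi_\phi$ be the orthogonal projection onto $\cT_\phi$.

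\begin{definition}[Otto's norm of a variation of the potential]
For $\phi\in K_+$ and $h\in\cH^1$, we set
\begin{equation}\label{eq:otto}
|h|_\phi=\|\Pi_\phi\nabla h\|=\sup\Big\{\langle\nabla h,\nabla f\circ\nabla\phi\rangle:\ f\in C^1_b(\R^d),\ \|\nabla f\|_{L^2(\pi(\phi))}\le1\Big\}.
\end{equation}
The \emph{length} of a piecewise $C^1$ curve $(\phi_t)$ in $K_+$ is $\int|\dot\phi_t|_{\phi_t}\dd t$.
\end{definition}

\begin{lemma}[The tangent space in the chart]\label{lem:tangent}
We have $\cT_\phi=(\nabla^2\phi)^{-1}\nabla\cH^1$, and $\phi\mapsto\Pi_\phi$ is continuous on $K_+$ in operator norm. In particular, $(\phi,h)\mapsto|h|_\phi$ is continuous on $K_+\times\cH^1$.
\end{lemma}
\begin{proof}
The map $\nabla\phi$ is injective on $\overline\Omega$ and has an invertible differential, so it extends to a $C^1$ diffeomorphism defined near $\overline\Omega$. The functions $f\circ\nabla\phi$ therefore include all polynomials, and their gradients are dense in $\nabla\cH^1$. The first claim follows from $\nabla f\circ\nabla\phi=(\nabla^2\phi)^{-1}\nabla(f\circ\nabla\phi)$. Multiplication by $(\nabla^2\phi)^{-1}$ is an operator $M_\phi:\nabla\cH^1\to L^2_\rho$ that is bounded above and below and norm-continuous in $\phi$. Hence $\Pi_\phi=M_\phi(M_\phi^*M_\phi)^{-1}M_\phi^*$ is norm-continuous.
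\end{proof}

\begin{lemma}[Comparison with flat norms \cite{LM26,HZ26}]\label{lem:compare}
For $\phi\in K_+$ and $h\in\cH^1$,
\[
\|h\|\le|h|_\phi\le\|\nabla h\|.
\]
\end{lemma}
\begin{proof}
The upper bound is clear. For the lower bound we may assume by continuity that $\phi$ and $h$ are polynomials. Write $\dv_\rho w=\dv w-z\cdot w$. Since $h$ has mean zero, the Neumann problem provides $g\in C^\infty(\overline\Omega)$ such that $w=(\nabla^2\phi)^{-1}\nabla g$ satisfies $-\dv_\rho w=h$ in $\Omega$ and $w\cdot z=0$ on $\partial\Omega$. A direct computation gives
\[
\dv_\rho\big(w\dv_\rho w-(w\cdot\nabla)w\big)=(\dv_\rho w)^2-|w|^2-\tr\big((\nabla w)^2\big).
\]
On $\partial\Omega$, the normal component of the field on the left is $|w|^2-w\cdot\nabla(z\cdot w)=|w|^2\ge0$. Differentiating $\nabla^2\phi\,w=\nabla g$ shows that $\nabla^2\phi\,\nabla w$ is symmetric, so $\nabla w$ has real eigenvalues and the trace term is nonnegative. Integration against $\rho$ yields $\|w\|\le\|h\|$. Since $w\in\cT_\phi$, we get $\|h\|^2=\langle\nabla h,w\rangle\le|h|_\phi\|h\|$.
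\end{proof}

\subsection{Recovering the Wasserstein distance}
Our measures will be carried by $K_+$. The next result shows that restricting curves to $K_+$ does not increase distances.

\begin{proposition}[Almost minimizing paths in $K_+$]\label{prop:length}
Let $\phi_0,\phi_1\in K_+$ and $\delta>0$. There is a polygonal path in $K_+$ from $\phi_0$ to $\phi_1$, with intermediate vertices in $\cQ$, whose length is at most $\W(\pi(\phi_0),\pi(\phi_1))+\delta$.
\end{proposition}
\begin{proof}
Let $(X_0,X_1)$ be an optimal coupling of $\pi(\phi_0)$ and $\pi(\phi_1)$. Put $\ell=(\E|X_1-X_0|^2)^{1/2}$ and $X_t=(1-t)X_0+tX_1$. Both measures have compact support, so we can fix $R$ with $|X_0|,|X_1|\le R-1$. Let $Y$ be independent of $(X_0,X_1)$, with a smooth density supported in $\Omega$. For $\varepsilon\in(0,1)$ and $t\in[0,1]$, set
\[
\nu_t=(1-\varepsilon)\operatorname{Law}(X_t+\varepsilon Y)+\varepsilon\operatorname{Unif}(R\Omega).
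\]
This measure is carried by $R\Omega$, where its density is the restriction of a smooth positive function of $(t,y)\in\R\times\R^d$. By Lemma \ref{lem:ift}, $\psi_t=\phi_{\nu_t}$ is a $C^1$ curve in $K_+$. For $f\in C^1_b(\R^d)$,
\[
\langle\nabla\dot\psi_t,\nabla f\circ\nabla\psi_t\rangle=\frac{\mathrm d}{\mathrm dt}\int f\dd\nu_t=(1-\varepsilon)\,\E\big[\nabla f(X_t+\varepsilon Y)\cdot(X_1-X_0)\big]\le\ell\,\|\nabla f\|_{L^2(\nu_t)}.
\]
By \eqref{eq:otto}, the curve $(\psi_t)$ has length at most $\ell$.

For $i=0,1$, join $\phi_i$ to $\psi_i$ by a segment. It lies in $K_+$ by convexity, and its length is at most $\|\nabla\phi_i-\nabla\psi_i\|$. This tends to $0$ with $\varepsilon$, because $\nu_i\to\pi(\phi_i)$ and $\pi$ is a homeomorphism. For small $\varepsilon$ we obtain a piecewise $C^1$ curve of length less than $\ell+\delta$. By Lemma \ref{lem:tangent}, this strict bound persists for a fine piecewise affine interpolation, and then for a small perturbation of its intermediate vertices into $\cQ$.
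\end{proof}

\begin{corollary}[Lipschitz dependence of the potential \cite{LM26}]\label{cor:LM}
For all $\mu,\nu\in\PP$, we have $\|\phi_\mu-\phi_\nu\|\le\W(\mu,\nu)$.
\end{corollary}
\begin{proof}
For potentials in $K_+$, combine Lemma \ref{lem:compare} and Proposition \ref{prop:length}. The general case follows by density.
\end{proof}

\subsection{The reference measures}
Fix an orthonormal basis $(e_k)_{k\ge1}$ of $\cH$ whose linear span is $\cQ$, and numbers $a_k\ge1$ such that
\begin{equation}\label{eq:sum}
\sum_ka_k^{-1/4}\|e_k\|_\cX<\infty.
\end{equation}
Let $A$ be the self-adjoint operator with $Ae_k=a_ke_k$. Let $\cN$ be the law of $\sum_ka_k^{-1/2}\xi_ke_k$, where the $\xi_k$ are independent standard Gaussian variables. Almost surely, this series converges absolutely in $\cX$. Thus, if $p_n$ is the orthogonal projection of $\cH$ onto $\cQ_n=\operatorname{span}(e_1,\dots,e_n)$, then $p_n\phi\to\phi$ in $\cX$ for $\cN$-a.e.~$\phi$.

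We consider functionals $D:\PP\to\R\cup\{\infty\}$ such that
\begin{equation}\label{eq:H}\tag{H}
\text{the lift $F=D\circ\pi$ is finite, continuous and bounded below on $K_+$.}
\end{equation}

\begin{definition}[Reference measures]
Under \eqref{eq:H}, $\m_D$ is the probability measure proportional to $e^{-F}1_{K_+}\cN$. We write $\m_0$ when $D=0$. Since $\pi$ is continuous and injective on $K_+$, it is a Borel isomorphism onto its image, and we also regard $\m_D$ as a measure on $\PP$.
\end{definition}

\begin{lemma}[Support of the reference measures]\label{lem:support}
We have $\cN(K_+)>0$ and $\cN(K\setminus K_+)=0$. The measure $\m_D$ has full support in $K$ and in $\PP$.
\end{lemma}
\begin{proof}
Under $\cN$, the variable $p_n\phi$ has a positive density on $\cQ_n$ and is independent of $\phi-p_n\phi$, which tends to $0$ in $\cX$. Since $\cQ$ is dense, $\cN$ charges every nonempty open subset of $\cX$. The density of $K_+$ then gives the statements on supports. Each line $\phi+\R q$ in $\cX$ meets $K\setminus K_+$ in one point, and $q\in\cQ_n$ for some $n$. Fubini's theorem gives $\cN(K\setminus K_+)=0$.
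\end{proof}

\section{The Wasserstein diffusion}\label{sec:otto}
Throughout this section, $D$ satisfies \eqref{eq:H} and $\m=\m_D$. We identify a function $u$ on $\PP$ with $u\circ\pi$.

\subsection{Definition and existence of the diffusion}
For a cylinder function $u$, put
\[
\G u(\phi)=\gw u(\pi(\phi))\circ\nabla\phi\in\cT_\phi,\qquad
\cE(u)=\int\|\G u\|^2\dd\m=\int\|\gw u(\mu)\|_{L^2(\mu)}^2\dd\m(\mu).
\]
The derivative of $u$ in a direction $h\in\cX$ is $\partial_hu=\langle\G u,\nabla h\rangle$.

We will work on finite-dimensional slices. Given $n$, write $\phi=x+y$ with $x=p_n\phi$, and let $K_y=\{x\in\cQ_n:x+y\in K_+\}$, an open convex set. Under $\m$, the conditional law of $x$ given $y$ has a Lebesgue density proportional to
\begin{equation}\label{eq:conditional}
1_{K_y}(x)\exp\big(-\tfrac12\langle Ax,x\rangle-F(x+y)\big).
\end{equation}

\begin{lemma}[Limits of cylinder functions on slices]\label{lem:slices}
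Let $u_j$ be cylinder functions with $u_j\to u$ in $L^2(\m)$ and $\G u_j\to G$ in $L^2(\m;L^2_\rho)$. Then $G(\phi)\in\cT_\phi$ for $\m$-a.e.~$\phi$. Moreover, for every $n$ and almost every $y$, the function $u(\cdot+y)$ belongs to $W^{1,2}_{\rm loc}(K_y)$, and $\partial_hu=\langle G,\nabla h\rangle$ for all $h\in\cQ_n$.
\end{lemma}
\begin{proof}
Pass to a subsequence along which the squared errors are summable. Then $\G u_j\to G$ almost everywhere, which proves the first claim. By Fubini's theorem, for almost every $y$ both convergences hold in $L^2$ of the density \eqref{eq:conditional}. This density is continuous and positive on $K_y$, so they hold in $L^2_{\rm loc}(K_y)$. The identity $\partial_hu_j=\langle\G u_j,\nabla h\rangle$ then passes to the limit.
\end{proof}

\begin{theorem}[Existence of the Wasserstein diffusion]\label{thm:exist}
The operator $\G$ is closable. The closure $(\cE,\cF)$ of $\cE$ is a conservative, local, quasi-regular Dirichlet form on $L^2(\PP,\m)$, with carr\'e du champ $\|\G u\|^2$. It therefore generates an $\m$-reversible diffusion with $\W$-continuous paths. Every bounded $\W$-Lipschitz function $u$ belongs to $\cF$ and satisfies $\|\G u\|\le\Lip(u)$.
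\end{theorem}
\begin{proof}
Suppose that $u=0$ in Lemma \ref{lem:slices}. Then, almost everywhere, $G(\phi)$ is orthogonal to every $\nabla e_k$, hence to $\nabla\cH^1$. On the other hand, $\nabla^2\phi\,G(\phi)\in\nabla\cH^1$ by Lemma \ref{lem:tangent}. Thus $\langle G,\nabla^2\phi\,G\rangle=0$, and $G=0$. This proves closability.

The chain rule $\G(\chi\circ u)=\chi'(u)\G u$, for $\chi\in C^1(\R)$ with bounded derivative, passes from cylinder functions to $\cF$. It gives the Markov property and locality, and $\cE(1)=0$.

Let $u$ be bounded and Lipschitz, and take $u_j$ as in Section \ref{sec:bg-df}(a). The sequence $\G u_j$ is bounded in $L^2(\m;L^2_\rho)$, so by Mazur's lemma suitable convex combinations of its tails converge strongly. Hence $u\in\cF$, and $\|\G u\|\le\Lip(u)$ by convexity of the norm. Quasi-regularity follows from this, see Appendix \ref{app:qr}. The diffusion is provided by \cite[Theorems IV.3.5 and V.1.11]{MR92}.
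\end{proof}

\subsection{Short-time behavior}
We now prove the converse of the last assertion of Theorem \ref{thm:exist}, and deduce the answer to (Q1).

\begin{theorem}[Intrinsic distance and Varadhan's formula]\label{thm:varadhan}
Every bounded $u\in\cF$ with $\|\G u\|\le1$ agrees $\m$-almost everywhere with a $1$-Lipschitz function on $(\PP,\W)$. Formula \eqref{eq:varadhan} holds for all Borel sets $U_0,U_1$ of positive measure.
\end{theorem}
\begin{proof}
$(i)$ \emph{Averaging over the high modes.}
Fix a bounded Borel representative of $u$, extended by $0$ outside $K_+$. Choose positive numbers $\delta_n\to0$ such that $\cN(\|\phi-p_n\phi\|_\cX\le\delta_n)\to1$. Let $\sigma_n$ be the law of $y=\phi-p_n\phi$ under $\cN$, conditioned on this event, and define
\[
u_n(x)=\int u(x+y)\dd\sigma_n(y),\qquad x\in\cQ_n.
\]
Since $u$ is bounded, $u_n\circ p_n-\E_\cN[u\,|\,p_n]\to0$ uniformly. By martingale convergence, $u_n(p_n\phi)\to u(\phi)$ for $\cN$-a.e.~$\phi$.

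The open convex set $O_n=\{x\in\cQ_n:\nabla^2x>\delta_nI\text{ on }\overline\Omega\}$ is contained in $K_y$ for $\sigma_n$-a.e.~$y$. Because $\G u(\phi)\in\cT_\phi$, we have $|\langle\G u(\phi),\nabla h\rangle|\le|h|_\phi$. Lemma \ref{lem:slices} therefore gives, in the sense of distributions on $O_n$,
\[
|\partial_hu_n(x)|\le N_n(x,h)\coloneqq\int|h|_{x+y}\dd\sigma_n(y),\qquad h\in\cQ_n.
\]
The function $N_n$ is continuous and bounded by $\|\nabla h\|$. After a modification on a Lebesgue null set, which does not affect the almost sure convergence above, $u_n$ is Lipschitz on $O_n$. By mollification,
\begin{equation}\label{eq:segment}
|u_n(x')-u_n(x)|\le\int_0^1N_n\big(x+s(x'-x),x'-x\big)\dd s\qquad\text{for all }x,x'\in O_n.
\end{equation}

\noindent$(ii)$ \emph{The Lipschitz bound.}
Let $S$ be the set of $\phi\in K_+$ such that $p_n\phi\to\phi$ in $\cX$ and $u_n(p_n\phi)\to u(\phi)$. It has full $\m$-measure. Let $\phi,\phi'\in S$ and $\delta>0$, and take the polygonal path of Proposition \ref{prop:length} from $\phi$ to $\phi'$. Replace its endpoints by $p_n\phi$ and $p_n\phi'$. For large $n$ all vertices belong to $O_n$, so we may sum \eqref{eq:segment} over the edges.

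By Lemma \ref{lem:tangent}, $N_n(x_n,h_n)\to|h|_x$ whenever $x_n\to x\in K_+$ and $h_n\to h$ in $\cX$. By dominated convergence, the sum of the right-hand sides tends to the length of the path. Hence $|u(\phi)-u(\phi')|\le\W(\pi(\phi),\pi(\phi'))+\delta$. So $u$ is $1$-Lipschitz on $\pi(S)$, and it extends from there to a $1$-Lipschitz function on $\PP$.

\noindent$(iii)$ \emph{Varadhan's formula.}
Let $S_i\subset\PP$ be the support of the restriction of $\m$ to $U_i$. The essential infimum of $\W$ on $U_0\times U_1$ equals $\ell=\inf_{S_0\times S_1}\W$. If $u$ is $1$-Lipschitz, then
\[
\essinf_{U_1}u-\esssup_{U_0}u=\inf_{S_1}u-\sup_{S_0}u\le\ell.
\]
By $(ii)$, this gives $\mathsf d(U_0,U_1)\le\ell$. The function $\min(\ell,\dist(\cdot,S_0))$ is admissible by Theorem \ref{thm:exist}, and it gives the reverse inequality. We conclude by Section \ref{sec:bg-df}(b).
\end{proof}

\subsection{Convergence to equilibrium}
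Let $\kappa=(\sum_k\|\nabla e_k\|^2/a_k)^{-1}$, which is positive by \eqref{eq:sum}. By the Cauchy--Schwarz inequality, $\langle Ah,h\rangle\ge\kappa\|\nabla h\|^2$ on $\cQ$.

\begin{theorem}[Logarithmic Sobolev inequality]\label{thm:lsi}
Suppose in addition that $D$ is $\lambda$-convex along generalized geodesics with anchor point $\rho$, where $\lambda>-\kappa$. Then
\[
\Ent_\m(u^2)\le\frac2{\kappa+\lambda}\,\cE(u)\qquad\text{for all }u\in\cF.
\]
\end{theorem}
\begin{proof}
By Fatou's lemma it suffices to treat cylinder functions. Equip $\cQ_n$ with the Euclidean norm $\|\nabla x\|$. The lift $F$ is $\lambda$-convex for this norm, so the density \eqref{eq:conditional} is $(\kappa+\lambda)$-strongly log-concave. It therefore satisfies the logarithmic Sobolev inequality with constant $\kappa+\lambda$ \cite[Proposition 3.1]{BL00}. The gradient of $u(\cdot+y)$ has norm at most $\|\G u\|$. Decomposing the entropy, we obtain
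\[
\Ent_\m(u^2)\le\frac2{\kappa+\lambda}\,\cE(u)+\Ent_\m\big(\E_\m[u^2\,|\,\phi-p_n\phi]\big).
\]
The $\sigma$-fields generated by $\phi-p_n\phi$ decrease to the tail field of $(\xi_k)$. This field is trivial under $\cN$, hence under $\m\ll\cN$. By reverse martingale convergence and the boundedness of $u$, the last term tends to $0$.
\end{proof}

\begin{corollary}[The case of the relative entropy]\label{cor:entropy}
Let $\gamma=e^{-V}\mathrm dx$ be a probability measure with $V$ finite and $\lambda$-convex, $\lambda\ge0$, and let $D=\beta\,\mathrm{KL}(\cdot|\gamma)$ with $\beta>0$. Then Theorems \ref{thm:exist} and \ref{thm:varadhan} apply, and the logarithmic Sobolev inequality holds with constant $\kappa+\beta\lambda$.
\end{corollary}
\begin{proof}
On $K_+$ we have $F(\phi)=\beta\int\big(V(\nabla\phi)-\log\det\nabla^2\phi\big)\dd\rho+\text{const}$. This function is nonnegative, continuous and $\beta\lambda$-convex.
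\end{proof}

\begin{remark}[Sharpness in $\beta$]
Take $\gamma=\cN(0,\lambda^{-1}I)$ and the $1$-Lipschitz function $u(\mu)=\int y_1\dd\mu(y)$. On a line $\{\phi+sz_1:s\in\R\}$, the function $u$ equals $s$ plus a constant, and the conditional law of $s$ is Gaussian with variance $(\beta\lambda+\langle Az_1,z_1\rangle)^{-1}$. The spectral gap is therefore at most $\beta\lambda+\langle Az_1,z_1\rangle$, and the best constant in Corollary \ref{cor:entropy} is $\beta\lambda+O(1)$.
\end{remark}

\section{The constrained stochastic flow}\label{sec:spde}
The flow of \cite{DLV26} is constrained in the norm $\|\nabla h\|$. We use the weaker norm $\|h\|$. By Corollary \ref{cor:LM} and Lemma \ref{lem:compare}, Lipschitz functions for this norm are $\W$-Lipschitz, and bounded velocity fields give bounded drifts.

\subsection{Definition and existence of the flow}
Let $\imath_K$ be the convex indicator function of $K$, and put
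\[
\Psi(\phi)=\tfrac12\|A^{1/2}\phi\|^2+\imath_K(\phi),\qquad\Psi_n(\phi)=\tfrac12\|A^{1/2}\phi\|^2+\tfrac n2\dist(\phi,K)^2.
\]
The domain of $\Psi$ contains $K_+\cap\cQ$, so its closure is $K$. The functionals $\Psi_n$ increase to $\Psi$, and $\partial\Psi_n=A+nr$, where $r=\mathrm{id}-\operatorname{proj}_K$ is monotone and Lipschitz. We want to solve
\begin{equation}\label{eq:inclusion}
\mathrm d\phi_t+\partial\Psi(\phi_t)\dd t\ni\mathrm dw_t
\end{equation}
for a rough forcing $w$. We encode $w$ by $\zeta_t=\int_0^te^{-(t-s)A}\dd w_s$. Let $\mathcal C$ be the space of continuous paths $[0,T]\to\cX$ starting at $0$, with the uniform norm. Call $\zeta\in\mathcal C$ \emph{regular} if it is $C^1$ with values in some $\cQ_k$. Regular paths are dense in $\mathcal C$. For them, $\dot w=\dot\zeta+A\zeta$ is continuous, and \eqref{eq:inclusion} is solved in Section \ref{sec:bg-hilbert}.

For any $\phi_0\in\cH$ and $\zeta\in\mathcal C$, the penalized solution is $\Phi_n(\phi_0,\zeta)=y+\zeta$, where
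\begin{equation}\label{eq:penal}
\dot y+Ay+nr(y+\zeta)=0,\qquad y_0=\phi_0.
\end{equation}
As $r$ is Lipschitz, this equation has a unique solution, continuous on $[0,T]$ and locally absolutely continuous on $(0,T]$.

\begin{proposition}[Pathwise solution of the constrained equation]\label{prop:skorokhod}
For $\phi_0\in K$ and $\zeta\in\mathcal C$, the paths $\Phi_n(\phi_0,\zeta)$ converge uniformly in $\cH$ to a $K$-valued path $\Phi(\phi_0,\zeta)$. The map $\Phi(\phi_0,\cdot)$ is the unique continuous extension to $\mathcal C$ of the solution map of \eqref{eq:inclusion} for regular paths.
\end{proposition}
\begin{proof}
Let $\|\zeta\|_{\mathcal C}\le M$. Below, $C$ may depend on $T$, $M$ and $\|\phi_0\|$, but not on $n$. Write $r_t=r(y_t+\zeta_t)$. Since $Mq+\zeta_t\in K$ and $r$ vanishes on $K$, monotonicity gives $\langle r_t,y_t-Mq\rangle\ge0$. Hence
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|y-Mq\|^2\le-\langle Ay,y-Mq\rangle\le\frac{M^2}4\langle Aq,q\rangle,
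\]
and $\sup_t\|y_t\|\le C$. Since $K$ is a cone, $\langle r_t,k\rangle\le0$ for every $k\in K$. Taking $k=\|h\|_\cX\,q\pm h$ gives
\[
|\langle r_t,h\rangle|\le-\langle r_t,q\rangle\,\|h\|_\cX\qquad\text{for all }h\in\cX.
\]
Testing \eqref{eq:penal} against $q$ gives
\[
-n\int_0^T\langle r_t,q\rangle\dd t=\langle y_T-y_0,q\rangle+\int_0^T\langle y_t,Aq\rangle\dd t\le C.
\]
Let $y'$ and $r'_t$ correspond to a second path with $\|\zeta'\|_{\mathcal C}\le M$. By monotonicity, $\frac12\frac{\mathrm d}{\mathrm dt}\|y-y'\|^2\le n\langle r_t-r'_t,\zeta_t-\zeta'_t\rangle$. The last two displays then yield
\[
\sup_t\|y_t-y'_t\|^2\le C\|\zeta-\zeta'\|_{\mathcal C}.
\]
The maps $\Phi_n(\phi_0,\cdot)$ are thus equicontinuous on bounded sets. For regular $\zeta$, they converge to the solution of \eqref{eq:inclusion} by Section \ref{sec:bg-hilbert}. The proposition follows by density.
\end{proof}

Let $B=\sum_kB^ke_k$ be a cylindrical Brownian motion on $\cH$, and let $Z_t=\sqrt2\int_0^te^{-(t-s)A}\dd B_s$. The process $X=Z$ satisfies, for every finite $p$,
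\begin{equation}\label{eq:increments}
\|\langle X_t-X_s,e_k\rangle\|_{L^p(\mathbb P)}\le C_p\min\big(|t-s|^{1/2},a_k^{-1/2}\big)\le C_p|t-s|^{1/4}a_k^{-1/4}.
\end{equation}
By \eqref{eq:sum} and Kolmogorov's criterion, any process that satisfies \eqref{eq:increments} and starts in $\cX$ has a version that is continuous in $\cX$. So $Z\in\mathcal C$ almost surely.

\begin{definition}[Constrained stochastic flow]
The solution of \eqref{eq:intro-spde} starting at $\phi_0\in K$ is the adapted process $\phi=\Phi(\phi_0,Z)$. We set $P_tf(\phi_0)=\E f(\phi_t)$.
\end{definition}

This process is the almost sure limit of $\phi^n=\Phi_n(\phi_0,Z)$, the mild solution of
\begin{equation}\label{eq:penal-spde}
\mathrm d\phi^n_t=-\big(A\phi^n_t+nr(\phi^n_t)\big)\dd t+\sqrt2\dd B_t.
\end{equation}
Suppose that $\tilde\phi$ solves the same equation with an additional drift $\theta_t$, possibly from another initial point. Since $A\ge1$ and $r$ is monotone, the difference $\Delta=\phi^n-\tilde\phi$ satisfies
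\begin{equation}\label{eq:contract}
\frac12\frac{\mathrm d}{\mathrm dt}\|\Delta_t\|^2\le-\|\Delta_t\|^2-\langle\theta_t,\Delta_t\rangle.
\end{equation}

\subsection{Smoothing of the semigroup}
The following theorem answers (Q2).

\begin{theorem}[Smoothing]\label{thm:smooth}
The process $(\phi_t)$ has the following properties.
\begin{enumerate}[$(i)$,leftmargin=*]
\item It is a Markov process on $K$, reversible for $\m_0$.
\item For bounded Borel $f$, we have $|P_tf(\phi_0)-P_tf(\phi_0')|\le\|f\|_\infty\|\phi_0-\phi_0'\|/\sqrt{e^{2t}-1}$.
\item For every $\phi_0\in K$ and $t>0$, the law of $\phi_t$ is absolutely continuous with respect to $\m_0$. Almost surely, $t\mapsto\phi_t$ is continuous from $(0,\infty)$ to $\cX$.
\end{enumerate}
Consequently, for $\phi_0=\phi_\mu$, the measures $\mu_t=\pi(\phi_t)$ form a Markov process on $\PP$ that satisfies \eqref{eq:intro-smooth}. Its paths are $\W$-continuous on $(0,\infty)$ and converge narrowly to $\mu$ as $t\to0$.
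\end{theorem}
\begin{proof}
$(i)$ By \eqref{eq:contract} with $\theta=0$, the maps $\Phi_n$ are $1$-Lipschitz in the initial point. Let $Z^{(s)}$ be the stochastic convolution of $B_{s+\cdot}-B_s$. The identity $\phi^n_{s+\cdot}=\Phi_n(\phi^n_s,Z^{(s)})$ then passes to the limit:
\begin{equation}\label{eq:flow}
\phi_{s+\cdot}=\Phi(\phi_s,Z^{(s)}).
\end{equation}
This gives the Markov property. Equation \eqref{eq:penal-spde} is a gradient system with a Lipschitz nonlinearity, and $A^{-1}$ has finite trace. It is therefore reversible for the probability measure $\m^n$ proportional to $e^{-n\dist(\cdot,K)^2/2}\cN$ \cite[Section 8.6]{DZ96}. By Lemma \ref{lem:support}, $\m^n\to\m_0$ in total variation. Hence $\phi^n$ started from $\m^n$ converges in law to $\phi$ started from $\m_0$, and the latter is reversible.

\noindent$(ii)$ Start $\tilde\phi$ at $\phi_0'$, with $\theta_s=(\coth(t-s)-1)\Delta_s$ for $s<t$. By \eqref{eq:contract}, $\|\Delta_s\|\le\|\Delta_0\|\sinh(t-s)/\sinh t$. Therefore $\theta$ is bounded, $\tilde\phi_t=\phi^n_t$, and
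\[
\int_0^t\|\theta_s\|^2\dd s\le\|\Delta_0\|^2\int_0^t\frac{e^{-2(t-s)}}{\sinh^2t}\dd s=\frac{2\|\Delta_0\|^2}{e^{2t}-1}.
\]
By Girsanov's theorem, $B+2^{-1/2}\int_0^\cdot\theta_s\dd s$ is a cylindrical Brownian motion under a probability measure $\mathbb Q$ with $2\,\mathrm{KL}(\mathbb Q|\mathbb P)\le\|\Delta_0\|^2/(e^{2t}-1)$. Under $\mathbb Q$, the process $\tilde\phi$ solves \eqref{eq:penal-spde} from $\phi_0'$. Pinsker's inequality gives the desired bound for the penalized semigroup. It passes to the limit for bounded continuous $f$. This bounds the total variation distance between the two laws, so the estimate holds for all bounded Borel $f$.

\noindent$(iii)$ If $\m_0(U)=0$, then $P_t1_U$ is continuous and nonnegative on $K$, and its $\m_0$-integral is zero. It vanishes identically, because $\m_0$ has full support in $K$. This is the absolute continuity.

Consider next the stationary process $\phi^n$, and let $g(\phi)=-a_k\langle\phi,e_k\rangle-n\langle r(\phi),e_k\rangle$. For $s<t$, the variable
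\[
\langle\phi^n_t-\phi^n_s,e_k\rangle-\int_s^tg(\phi^n_v)\dd v
\]
is centered Gaussian with variance $2(t-s)$. By reversibility, so is $\langle\phi^n_s-\phi^n_t,e_k\rangle-\int_s^tg(\phi^n_v)\dd v$. Subtracting the two, we see that $\langle\phi^n_t-\phi^n_s,e_k\rangle$ has $L^p$ norm at most $C_p(t-s)^{1/2}$. By Fatou's lemma this remains true for the stationary process $\phi$. The other bound in \eqref{eq:increments} follows from $\m_0\le\cN/\cN(K_+)$. So the stationary process has a version that is continuous in $\cX$. Since it is itself continuous in $\cH$, it is indistinguishable from that version. For an arbitrary starting point, absolute continuity and the Markov property give continuity in $\cX$ on $[s,\infty)$ for every $s>0$.

Finally, $\mu_t$ is well defined and $\W$-continuous for $t>0$ by $(iii)$, and it is Markov because $\pi$ is injective. Estimate \eqref{eq:intro-smooth} follows from $(ii)$ and Corollary \ref{cor:LM}. As $t\to0$, the convex functions $\phi_t$ converge to $\phi_\mu$ in $L^2(\rho)$. Their gradients then converge almost everywhere, which gives narrow convergence.
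\end{proof}

\begin{remark}[Mixing]
Integrating \eqref{eq:intro-smooth} against $\m_0(\mathrm d\nu)$ shows that, from every starting point, the law of $\mu_t$ converges to $\m_0$ in total variation at rate $e^{-t}$.
\end{remark}

\subsection{Regularization by noise}
Let $b:[0,T]\times\R^d\times\PP\to\R^d$ be Borel, with $\|b(t,\cdot,\mu)\|_{L^2(\mu)}\le L$ for all $t$ and $\mu$. The equation
\begin{equation}\label{eq:CE}
\partial_t\mu_t+\dv\big(b(t,\cdot,\mu_t)\,\mu_t\big)=0
\end{equation}
may have no solution or several. Indeed, for $b=g(\int y\dd\mu(y))$ it reduces to an ordinary differential equation with an arbitrary bounded right-hand side $g$.

We first write \eqref{eq:CE} in the chart. For $\phi\in K_+$, let $v=b(t,\cdot,\pi(\phi))\circ\nabla\phi$. By the Lax--Milgram theorem, there is a unique $\hat b=\hat b(t,\phi)\in\cH^1$ such that
\[
\langle\nabla\hat b-v,(\nabla^2\phi)^{-1}\nabla h\rangle=0\qquad\text{for all }h\in\cH^1.
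\]
By Lemma \ref{lem:tangent}, this means that $\Pi_\phi\nabla\hat b=\Pi_\phi v$. Testing against the fields $\nabla f\circ\nabla\phi_t$ shows that a $C^1$ curve in $K_+$ solves $\dot\phi_t=\hat b(t,\phi_t)$ for a.e.~$t$ if and only if $\pi(\phi_t)$ solves \eqref{eq:CE}. The map $\hat b$ is Borel, and Lemma \ref{lem:compare} gives
\begin{equation}\label{eq:bounded}
\|\hat b(t,\phi)\|\le|\hat b(t,\phi)|_\phi\le\|v\|\le L,
\end{equation}
however degenerate $\nabla^2\phi$ may be. We put $\hat b=0$ on $K\setminus K_+$.

\begin{definition}[Noisy continuity equation]
A \emph{weak solution} of
\begin{equation}\label{eq:noisy}
\mathrm d\phi_t=\hat b(t,\phi_t)\dd t-A\phi_t\dd t+\sqrt2\dd B_t+\mathrm d\eta_t,\qquad\mu_t=\pi(\phi_t),
\end{equation}
starting at $\mu$ consists of a filtered probability space, a cylindrical Brownian motion $B$, and a continuous adapted $K$-valued process $\phi$ such that
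\[
\phi=\Phi\Big(\phi_\mu,\ Z+\int_0^\cdot e^{-(\cdot-s)A}\,\hat b(s,\phi_s)\dd s\Big).
\]
The integral belongs to $\mathcal C$, since its $k$th coefficient is continuous and bounded by $L/a_k$.
\end{definition}

\begin{theorem}[Well-posedness for bounded measurable velocity fields]\label{thm:reg}
For every $\mu\in\PP$, equation \eqref{eq:noisy} has a weak solution on $[0,T]$, and this solution is unique in law. It has the path properties of Theorem \ref{thm:smooth}, and $\phi_t\in K_+$ almost surely for each $t>0$. If $(\mu_t)$ and $(\nu_t)$ are solutions starting at $\mu$ and $\nu$, then for bounded Borel $f$,
\[
|\E f(\mu_t)-\E f(\nu_t)|\le4\max\big(t^{-1/2},40L\big)\,\|f\|_\infty\,\W(\mu,\nu).
\]
\end{theorem}
\begin{proof}
$(i)$ \emph{Existence and uniqueness.}
Let $\phi=\Phi(\phi_\mu,Z)$ and
\[
R_T=\exp\Big(\frac1{\sqrt2}\int_0^T\langle\hat b(s,\phi_s),\mathrm dB_s\rangle-\frac14\int_0^T\|\hat b(s,\phi_s)\|^2\dd s\Big).
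\]
By \eqref{eq:bounded} and Girsanov's theorem, $\phi$ is a weak solution under $R_T\mathbb P$. Conversely, given a weak solution, the process $\tilde B=B+2^{-1/2}\int_0^\cdot\hat b(s,\phi_s)\dd s$ is a cylindrical Brownian motion under an equivalent measure. The solution is the image under $\Phi(\phi_\mu,\cdot)$ of the stochastic convolution of $\tilde B$, and the original measure has density $R_T$, computed with $\tilde B$. This determines its law. That law is equivalent to the law of the process without drift, which gives the almost sure statements.

\noindent$(ii)$ \emph{A variance bound.}
From now on, $\phi$ is the process without drift. Shifting $B$ by a Cameron--Martin path $g$ adds the drift $\sqrt2\,\dot g$. By \eqref{eq:contract}, this moves $\phi^n_\tau$, and hence $\phi_\tau$, by at most $\sqrt{2\tau}\,\|\dot g\|_{L^2(0,\tau;\cH)}$. The Gaussian Poincar\'e inequality \cite[Chapter 5]{Bog98} gives
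\begin{equation}\label{eq:variance}
\Var u(\phi_\tau)\le2\tau\Lip(u)^2
\end{equation}
for every Lipschitz function $u$ on $\cH$ and every starting point in $K$.

\noindent$(iii)$ \emph{The Lipschitz estimate.}
The construction in $(i)$ applies from any time and any point of $K$. It defines Markov operators $P^b_{s,t}$, which satisfy the Chapman--Kolmogorov identity by \eqref{eq:flow}. Assume that $\|f\|_\infty\le1$ and, for now, that $L\sqrt t\le\frac1{40}$. Let $\tau=t/N$ and $u_j=P^b_{j\tau,t}f$ for $0\le j\le N$. We do not yet know that $u_j$ is Lipschitz, so we use the seminorm
\[
[u]=\sup_{\psi,\psi'\in K}\frac{|u(\psi)-u(\psi')|}{\|\psi-\psi'\|+\sqrt\tau},
\]
which is finite for bounded $u$. The function $\inf_{\psi\in K}\{u(\psi)+[u]\,\|\cdot-\psi\|\}$ is $[u]$-Lipschitz and differs from $u$ by at most $\sqrt\tau\,[u]$ on $K$. By \eqref{eq:variance}, the standard deviation of $u(\phi_\tau)$ is therefore at most $3\sqrt\tau\,[u]$.

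The Girsanov density over one time step has mean $1$ and variance at most $e^{L^2\tau/2}-1\le L^2\tau$. The function $v_j=u_j-P_\tau u_{j+1}$ is the covariance of this density with $u_{j+1}(\phi_\tau)$. Hence
\[
\|v_j\|_\infty\le3L\tau\,[u_{j+1}].
\]
Moreover, $[P_{k\tau}v]\le2\|v\|_\infty/\sqrt{(k+1)\tau}$ for every integer $k\ge0$. This is trivial for $k=0$, and follows from Theorem \ref{thm:smooth}$(ii)$ otherwise. The telescoping identity $u_i=P_{(N-i)\tau}f+\sum_{j=i}^{N-1}P_{(j-i)\tau}v_j$ now gives
\[
[u_i]\le\frac2{\sqrt{(N+1-i)\tau}}+6L\sqrt\tau\sum_{j=i+1}^N\frac{[u_j]}{\sqrt{j-i}},\qquad0\le i\le N.
\]
Let $\Theta=\max_i\sqrt{(N+1-i)\tau}\,[u_i]$. By convexity of the integrand,
\[
\sum_{j=i+1}^N\frac1{\sqrt{(j-i)(N+1-j)}}\le\int_0^1\frac{\mathrm ds}{\sqrt{s(1-s)}}<\frac{19}6,
\]
so that $\Theta\le2+19L\sqrt{t+\tau}\,\Theta$. For large $N$ this gives $\Theta\le4$, and thus $[u_0]\le4/\sqrt t$. Letting $N\to\infty$ shows that $P^b_{0,t}f$ is $4t^{-1/2}$-Lipschitz on $K$.

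If $t>t_0=(40L)^{-2}$, apply this bound at time $t_0$ to the function $P^b_{t_0,t}f$, which is bounded by $1$. Corollary \ref{cor:LM} completes the proof.
\end{proof}

\appendix
\section{Omitted proofs}\label{app}

\subsection{Smooth curves of targets}
The next lemma is the usual openness step of the continuity method. See \cite{CDK26} for a more general statement.

\begin{lemma}[Differentiability of the potential]\label{lem:ift}
For $t\in[0,1]$, let $\nu_t=g_t1_{R\Omega}\dd y$ be probability measures, where $(t,y)\mapsto g_t(y)$ is smooth and positive on $\R\times\R^d$. Then $t\mapsto\phi_{\nu_t}$ is a $C^1$ curve in $K_+$.
\end{lemma}
\begin{proof}
Fix $t_0\in[0,1]$ and $\alpha\in(0,1)$. By Section \ref{sec:bg-ot}, the potential $\phi=\phi_{\nu_{t_0}}$ is smooth and belongs to $K_+$. Writing $\rho$ also for the source density, consider
\[
(t,\psi,c)\longmapsto\Big(\log\det\nabla^2\psi+\log g_t(\nabla\psi)-\log\rho-c,\ \ \tfrac12\big(|\nabla\psi|^2-R^2\big)\big|_{\partial\Omega}\Big).
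\]
This map is $C^1$ from a neighborhood of $(t_0,\phi,0)$ in $\R\times(\cH\cap C^{2,\alpha}(\overline\Omega))\times\R$ to $C^\alpha(\overline\Omega)\times C^{1,\alpha}(\partial\Omega)$, and it vanishes at that point. Its derivative in $(\psi,c)$ there is $(h,c)\mapsto(\mathcal Lh-c,\nabla\phi\cdot\nabla h)$, where $\mathcal L$ is uniformly elliptic and has no zeroth-order term.

The function $|\nabla\phi|^2$ attains its maximum at every point of $\partial\Omega$. Its gradient $2\nabla^2\phi\,\nabla\phi$ does not vanish there, so it is a positive multiple of the outer normal $z$. Hence $\nabla\phi\cdot z>0$, and the boundary condition is strictly oblique. By Schauder theory \cite[Section 6.7]{GT01}, the derivative is a Fredholm operator of index zero. It is injective: if $\mathcal Lh=c$, say with $c\ge0$, and $\nabla\phi\cdot\nabla h=0$ on $\partial\Omega$, then $h$ is constant by the strong maximum principle and Hopf's lemma, so $h=0$ and $c=0$.

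The implicit function theorem gives a $C^1$ curve $(\psi_t,c_t)$ of zeros near $t_0$, with $\psi_t\in K_+$. The set $\nabla\psi_t(\Omega)$ is bounded and open, and its boundary lies in the sphere of radius $R$, so it equals $R\Omega$. Comparing total masses gives $c_t=0$. Thus $\pi(\psi_t)=\nu_t$, and $\psi_t=\phi_{\nu_t}$.
\end{proof}

\subsection{Quasi-regularity}\label{app:qr}
We follow R\"ockner and Schmuland \cite{RS95}. Cylinder functions are continuous and dense in $\cF$, and countably many of them separate points. It remains to find a nest of compact sets.

Let $(\nu_i)$ be dense in $\PP$, and let $u_n=\min(1,\min_{i\le n}\W(\cdot,\nu_i))$. These functions are $1$-Lipschitz and decrease to $0$. So $\cE(u_n)\le1$, and $u_n\to0$ weakly in $\cF$. By Mazur's lemma, some finite convex combinations of the $u_n$ tend to $0$ strongly in $\cF$. By \cite[Proposition III.3.5]{MR92}, a subsequence of these tends to $0$ uniformly on each member of a nest of closed sets. Each combination dominates $u_n$ for all large $n$, so $u_n\to0$ uniformly on these sets as well. The sets are therefore totally bounded, and they are compact because $\PP$ is complete.

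\end{document}
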